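\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Gr}{\mathfrak{G}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Theorem \ref{main}}
\newtheorem{quR}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}

\begin{document}
\title[Intermediate growth and polynomial conjugacy growth]{A group of intermediate growth with polynomial conjugacy growth}
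\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated simple torsion group of intermediate growth whose ball of radius $n$ meets only $O(n\log^3 n)$ conjugacy classes. Thus the analogue of Gromov's theorem for conjugacy growth, conjectured by Guba and Sapir for amenable groups, fails even among groups of subexponential growth.
\end{abstract}
\maketitle

\section{Introduction}
In this paper we show that a group of intermediate growth can have almost linear conjugacy growth. For a group $G$ with finite symmetric generating set $S$, write $\B(n)$ for the ball of radius $n$. The \emph{growth rate} of $G$ is $\lim_n |\B(n)|^{1/n}$, and its \emph{conjugacy growth function} is
\[
c_{G,S}(n)=\#\{\text{conjugacy classes of $G$ that meet }\B(n)\}.
\]

By Gromov's theorem \cite{Gro}, groups of polynomial growth are virtually nilpotent. Polynomial conjugacy growth has no such consequence in general: Osin \cite{Os} constructed infinite finitely generated groups with two conjugacy classes, and Hull and Osin \cite{HO} realised essentially every conceivable function. These examples come from small cancellation theory, and the following is the second half of \cite[Conjecture 2.1]{GS}.

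\begin{conj}[Guba--Sapir]\label{conj}
An amenable group of polynomial conjugacy growth is virtually nilpotent.
\end{conj}

Guba and Sapir single out Grigorchuk's groups and similar groups of subexponential growth as test cases, and doubt that any of them has polynomial conjugacy growth. The conclusion of the conjecture holds for soluble groups \cite{BC} and for linear groups \cite{BCLM}, and Fink \cite{Fi} proved superpolynomial lower bounds for certain branch groups, including the first Grigorchuk group. We show that subexponential growth does not suffice.

\begin{mainthm}
There is an infinite simple torsion group $G=\langle S\rangle$ of intermediate growth in which elements of the same order are conjugate, and $c_{G,S}(n)\le 200\,n\log^3 n$ for all large $n$.
\end{mainthm}

As in \cite{Os,HO}, the group is a direct limit of epimorphisms, but the terms are finite extensions of graph products of copies of $\Alt(5)$. In Section \ref{sec:growth} we lower the growth rate of such a group, and make its torsion elements of equal order conjugate, by means of large alternating quotients. These quotients have superpolynomially many element orders, and order is a conjugacy invariant; this is the main obstacle. In Section \ref{sec:orders} we pass to a finer quotient in which short elements have few orders. In Section \ref{sec:main} we return to the original class of groups without losing any of these properties.

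Several ideas come from earlier work. The growth estimates rest on the inverted orbits of Bartholdi and Erschler \cite{BE}, which Sauer and Schesler \cite{SS1,SS2} have used to produce small growth rates in large groups, including an acylindrically hyperbolic one. The embedding in Lemma \ref{reduced} is a form of that of Haglund and Wise \cite{HW}. Lemma \ref{bend} is a version of bending, and Lemma \ref{alt} follows the method of joining coset diagrams. Proposition \ref{orders} is a version of Wise's omnipotence \cite{Wi}, extended to special groups by Shepherd \cite{Sh}, with control on the exponent and on conjugacy. The first simple groups of intermediate growth are due to Nekrashevych \cite{Ne}.

\section{Preliminaries}
Throughout, $L=\Alt(5)$, actions are on the left, and logarithms are to base $2$. Quotients carry the image of the generating set $S$, and a bar denotes the image in the finite quotient under discussion.

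\subsection{Graph-wreath products}
Let a finite group $Q$ act vertex-transitively on a finite simple graph with vertex set $X$, and let $W$ be the graph product of copies $L_y$ ($y\in X$) of $L$, called \emph{lamps}. Following \cite{KM} we call $H=W\rtimes Q$ a \emph{graph-wreath product}. Two vertices are \emph{distant} if they are distinct and not adjacent.

\begin{defn}
We write $H\in\cH$ if $H$ is perfect, $Q$ is faithful on $X$, and for $x\in X$ the star $\st(x)$ and every $Q_x$-orbit have fewer than $|X|/4$ elements.
\end{defn}

Fix $x\in X$ and identify $L$ with $L_x$. Call $q\in Q$ distant if $qx$ is distant from $x$, and let $\cA$ be the set of $q$ with $qx$ adjacent to $x$. Then
\begin{equation}\label{pres}
H=\langle Q,L \mid [L,Q_x]=1,\ [L,qLq^{-1}]=1\ (q\in\cA)\rangle .
\end{equation}
If $H\in\cH$, then any two vertices have a common distant vertex, and the distant elements generate $Q$ and form at least four double cosets of $Q_x$. Fix a distant $q'$ and put
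\[
F=\langle L,q'Lq'^{-1}\rangle,\quad C=\langle Q_x,L_y:y\in\lk(x)\rangle,\quad C'=q'Cq'^{-1},\quad N=L\times C.
\]
Let $H_*=L^X\rtimes Q=H/K_*$, and let $e(H)$ be the exponent of $H_*$. Since $H$ acts on a CAT(0) building \cite{Da}, every finite subgroup is conjugate into $L^\sigma\rtimes Q_\sigma$, where $\sigma$ is a clique and $Q_\sigma$ its stabiliser. In particular finite subgroups embed in $H_*$. Let $\tau(H)$ be twice the largest syllable length of the $W$-component of an element of $S$, and let $\kappa(H)$ be the maximum of $\tau(H)$ and the number of divisors of $e(H)$.

The elements of $\cE=H/C$ are called \emph{sides}, and $wqC$ has \emph{type} $qx$. The sides of type $y$ are the edges of the Bass--Serre tree $T_y$ of $W=W_{X\setminus y}*_{W_{\lk y}}W_{\st y}$. For a finite quotient $Y=H/K$ put $\cE_Y=Y/\bar C$.

\begin{defn}
A finite quotient $Y$ is \emph{admissible} if
\begin{enumerate}[(P1)]
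\item every element of $(F\cup N\cup Q)^6$ that is trivial in $Y$ is trivial in $H_*$;
\item $\bar F\cap\bar C=\bar F\cap\bar C'=1$;
\item $Y$ is faithful on $\cE_Y$.
\end{enumerate}
\end{defn}

If $Q$ is faithful on $X$ then $H_*$ is admissible. Assume (P1). Join $g\bar C$ to $g'\bar C$ when $g^{-1}g'\in\bar N\bar\cA\bar N$, and let $R$ be the right-angled Artin group of this graph, with generators $t_v$ ($v\in\cE_Y$). By \eqref{pres}, the rules $q\mapsto\bar q$ and $l\mapsto t_{\bar C}^{-1}\,\bar l\,t_{\bar C}$ define a homomorphism $\rho:H\to R\rtimes Y$. Explicitly, if $w=l_1\cdots l_m$ with $l_i\in q_iLq_i^{-1}$, then the $R$-component of $\rho(wq)$ is
\begin{equation}\label{word}
\prod_i t_{e_i}^{-1}t_{e_i'},\qquad e_i=l_1\cdots l_{i-1}q_iC,\quad e_i'=l_1\cdots l_iq_iC .
\end{equation}
We call the sides $e_i,e_i'$ the \emph{path} of $wq$. The \emph{crossing numbers} of $k\in K$ are the exponent sums of the $t_v$ in $\rho(k)$. The paths of elements of $C$ consist of sides adjacent to $C$. By (P1), their images in $\cE_Y$, and likewise those for $C'$, are disjoint from the images of the paths of elements of $F$.

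\begin{lem}\label{reduced}
If $l_1\cdots l_m$ is reduced, so is the word \eqref{word}. Hence $\rho$ is injective.
\end{lem}
\begin{proof}
Otherwise some $i<j$ contribute the same generator $t_v$, and all letters between the two are adjacent to $v$. Put $y_k=q_kx$. If $y_{i+1},\dots,y_{k-1}$ are adjacent to $y_i$, then the sides contributed by $i$ and $k$ have relative position in $Nq_i^{-1}q_kN$. So (P1) shows inductively that $y_k$ is adjacent to $y_i$ for $i<k<j$, and then that $y_j=y_i$. This is a contradiction.
\end{proof}

In the next three lemmas $K\le K_*$ is normal and of finite index in $H$. For a prime $p$, let $K[p]$ consist of the elements of $K$ whose crossing numbers are all divisible by $p$.

\begin{lem}\label{indep}
Removing at most four edges from $K\backslash T_y$ leaves it connected. So four sides of $Y$ of the same type define an epimorphism from $K$ onto a free group of rank four, and their crossing numbers are independent.
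\end{lem}
\begin{proof}
The graph is edge-transitive. It is simple with all degrees at least $60$, as one sees by mapping it to the complete bipartite graph $K_*\backslash T_y$. The connectivity of a connected edge-transitive graph is its least degree \cite{Wa}.
\end{proof}

\begin{lem}\label{inherit}
Let $K'\le K$ be normal and of finite index in $H$, and an intersection of kernels of homomorphisms of $K$, each of which kills the stabiliser in $K$ of some side. If $H/K$ satisfies \textup{(P3)}, so does $H/K'$. If $H/K$ is admissible, so is $H/K[p]$.
\end{lem}
\begin{proof}
An element fixing all sides modulo $K'$ lies in $K$, and is congruent modulo $K'$ to an element of the stabiliser in $K$ of any given side. So it lies in $K'$. This applies to $K[p]$. If $f\in F$ and $c\in C\cup C'$ agree modulo $K[p]$, then both lie in $K$ and their vectors of crossing numbers have disjoint supports, so both lie in $K[p]$.
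\end{proof}

Let $M\le H$ be finitely generated, and let $\cE_0$ be a finite set of sides containing the paths of a symmetric generating set. Then $M\cE_0$ contains the paths of all elements of $M$.

\begin{lem}\label{thin}
Suppose that any two vertices have a common distant vertex and that $KM\cE_0\ne\cE$. For suitable primes $p_1,p_2$, which may be taken arbitrarily large, $K'=K[p_1][p_2]$ satisfies $K'M\cE_0\neq\cE$ and has the following property. There is a constant $b$ such that, for every prime $p$, every set $g_0Mg_1Mg_2Mg_3$ has density at most $b/p^2$ in $H/K'[p]$.
\end{lem}
\begin{proof}
Let $e\notin KM\cE_0$, and let $e'$ be a side whose type is distant from that of $e$. The group $V=K/K[p_1]$ is transitive on the lifts of $Ke'$. The crossing number with $e$ is non-zero on $V$, but vanishes on $M\cap K$ and on the stabiliser of $e'$. As $M\cE_0$ consists of at most $|H/K|\,|\cE_0|$ orbits of $M\cap K$, it contains a proportion at most $|H/K|\,|\cE_0|/p_1$ of these lifts.

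Repeating the argument once, we find that modulo $K'$ the set $M\cE_0$ contains less than a sixth of the sides of each type. So any three translates of it miss two sides of the same type. By Lemma \ref{indep}, any three conjugates of $M\cap K'$ span a subspace of codimension at least two in $K'/K'[p]$. The given set lies in $|H/K'|^3$ cosets of such subspaces.
\end{proof}

\subsection{The first Grigorchuk group}
Let $\Gr$ be the first Grigorchuk group, with its four standard generators, and let $\Omega$ be the orbit of the ray $1^\infty$. We use the following facts.
\begin{enumerate}[(G1)]
\item The Schreier graph of $\Omega$ has linear growth. For a word $s_1\cdots s_\ell$ there are $O(\ell^{0.77})$ points of the form $s_1\cdots s_i1^\infty$ \cite[Section 4]{BE}.
\item $\Gr$ is transitive on each level of the binary tree. By contraction, the balls of radius $\ell$ about $1^\infty$ and about $1^j$ are isomorphic once $j\ge\log\ell+O(1)$.
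\item An element of length $n$ has order a power of $2$ that is $O(n^{3/2})$ \cite{BS}.
\end{enumerate}

\begin{lem}\label{inverted}
Let $Z_\infty=H\times_K\Omega$ be induced from a homomorphism to $\Gr$ of a finite index subgroup $K$ of $H$. Let $\Sigma_0\subset Z_\infty$ be finite, with $\ell$-neighbourhood $\Theta_\ell$. Then there is a constant $b$ with $|\Theta_\ell|\le b\ell$ for which the following holds. Let $\beta:H\to W'\rtimes Y$ be a homomorphism to a graph-wreath product. Let $\iota$ map $\Theta_\ell$ onto a clique, commuting with the generators wherever this makes sense, and suppose $\beta(S)\subset L^{\iota(\Sigma_0)}Y$. Then for $g\in\B(\ell)$ the $W'$-component of $\beta(g)$ is supported on at most $b\ell^{0.77}$ points of $\iota(\Theta_\ell)$.
\end{lem}
\begin{proof}
For $g=s_1\cdots s_\ell$ the support lies in the image of $\bigcup_i s_1\cdots s_i\Sigma_0$. Sort these points by their image in $H/K$. Those with a given image are obtained by applying the prefixes of one word of length $O(\ell)$ in $\Gr$ to boundedly many fixed points of $\Omega$. Now use (G1).
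\end{proof}

\section{Quotients of small growth rate}\label{sec:growth}
\subsection{Bending}
The next lemma maps $H$ to new graph-wreath products. We allow the new lamps to be copies of $J=L$ or $J=L\times L$. For a subset $\Sigma$ of a clique, $J_\Sigma$ is the diagonal subgroup of $J^\Sigma$.

\begin{lem}\label{bend}
Let $Y'\to Y$ be finite quotients of $H$, where $Y$ satisfies \textup{(P1)} and \textup{(P2)} and the image of $F$ in $Y'$ embeds in $Y$. Let $X'$ be a transitive $Y'$-set with an equivariant map to $\cE_Y$, and let $\Sigma$ be a non-empty $C$-invariant subset of the fibre over $\bar C$. Take an invariant graph on $X'$ in which $(N\cup N\cA N\cup F\cup Fq')\Sigma$ is a clique, and let $W'$ be the graph product of copies of $J$. Then $H\to Y'$ lifts to a homomorphism $\beta:H\to W'\rtimes Y'$ with image $\langle J_\Sigma,Y'\rangle$, and $\beta(u)$ is conjugate to $\bar u$ in $W'\rtimes Y'$ for every $u$ of finite order.
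\end{lem}
\begin{proof}
By (P1) and (P2), the sets $f\Sigma$ and $fq'\Sigma$ ($f\in\bar F$) are pairwise disjoint, and $L\Sigma\cap\cA L\Sigma=\emptyset$. Choose generators $a_1,a_2$ of $J$ and $l_0\in L$ of order $3$. Let $t$ equal $a_1$ on $\Sigma$ and $a_2$ on $l_0\Sigma$. Then $t$ commutes with $\bar C$ and with $t_{qx}=\bar qt\bar q^{-1}$ for $q\in\cA$. So $q\mapsto\bar q$, $l\mapsto t^{-1}\bar lt$ respects \eqref{pres}, and this defines $\beta$. On $L^\sigma\rtimes Q_\sigma$ the map $\beta$ is $u\mapsto\bar u$ followed by conjugation by $\prod_{y\in\sigma}t_y$. This gives the last claim.

The kernel $F_0$ of $F\to Y'$ is the fundamental group of the coset graph of $\bar F$, with one edge for each element of $\bar F$ and one vertex for each coset of its two lamps. This graph is $60$-connected by \cite{Wa}. The map $\beta$ sends $F_0$ into the direct product of the groups $J_{f\Sigma}$ and $J_{fq'\Sigma}$. Each coordinate is obtained by assigning $a_1^{\pm1}$ and $a_2^{\pm1}$ to two edges and $1$ to all others, and different coordinates use different pairs of edges. Four edges do not disconnect the graph, and each $a_i$ normally generates $J$, so $F_0$ maps onto every pair of coordinates. As $J$ is perfect, it maps onto the whole product. Thus $\beta(H)$ contains $J_\Sigma$ and $t$, and hence $Y'$.
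\end{proof}

\subsection{Alternating quotients}
\begin{lem}\label{alt}
Let $H\in\cH$ and let $\Xi\subset H$ be finite. There are an $H$-set $Z_\infty$ as in Lemma \ref{inverted}, a point $z\in Z_\infty$, and for large $j$ finite $H$-sets $Z_j$ of strictly increasing size $O(2^j)$, such that:
\begin{enumerate}[(i)]
\item $H$ acts on $Z_j$ as $\Alt(Z_j)$, and $\Xi$ injects into this group;
\item every finite subgroup that meets $W$ trivially acts freely on $Z_j$;
\item the ball of radius $\ell$ about $z$ embeds in $Z_j$, as a labelled graph, once $j\ge\log\ell+O(1)$;
\item $Q$ acts freely on $Qz$, and $L_y$ fixes $Q_xz$ pointwise for $y\in\st(x)$.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Diagrams.} Take a set of \emph{hubs} $i$, and for each hub $60$ free $Q$-orbits $Qz_{i,l}$ ($l\in L$), called \emph{sheets}. Call $Q_xz_{i,l}$ a \emph{port}. Glue some disjoint pairs of sheets by identifications $z_{i,l}=qz_{i',l'}$, where the \emph{label} $q$ is distant, and call the unglued sheets \emph{leaves}. Let $l'\in L$ send $qz_{i,l}$ to $qz_{i,l'l}$ for $q\in Q_x$ and fix the points outside the ports. A point of a leaf is moved by exactly one lamp, and any other point by exactly two lamps, which are distant. So \eqref{pres} holds and we obtain an $H$-set.

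For (ii), let $wq$ fix a point, where $w\in L^\sigma$ and $1\neq q\in Q_\sigma$. The lamps in $\sigma$ have disjoint supports, so the point lies in the support of one $L_y$ with $y\in\sigma$, and $qy=y$. But $L_y\times Q_y$ acts freely on that support.

Choose distant $q_0,q_*$ with $q_*\notin Q_xq_0^{\pm1}Q_x$. Given a $\Gr$-set, use its points as hubs and realise each edge of its Schreier graph by a gluing with label $q_0$, using eight fixed values of $l$. The result is induced from the stabiliser of a point in the one-hub diagram. For $\Omega$ this is $Z_\infty$, and (iv) holds for $z=q_0z_{1^\infty,l}$ in a leaf.

To define $Z_j$, take the diagram of level $j$ and attach a path of hubs, independent of $j$, at a hub farthest from $1^j$. Then (iii) follows from (G2). We choose the path as follows.

(a) Every non-trivial element $qw$ of $\Xi^{-1}\Xi$ acts non-trivially, and so does $g_*=[l,q_*lq_*^{-1}]$ for some fixed $l\ne1$. For $w=1$ this is automatic. Otherwise, read a reduced word for $w$ from the right. Select its first letter, and then repeatedly the next letter whose vertex is not adjacent to that of the last one selected; consecutive selected vertices are distant. Include a string of hubs, one for each selected letter, with labels chosen so that these letters carry a point across the successive hubs. The other letters fix this point when they are applied, so it ends on a different sheet.

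(b) For each distant $q$ some hub carries a loop with label $q$, and successive such hubs are joined by two gluings with labels $q_0,q_0^{-1}$. A point of $W\backslash Z_j$ is then fixed by all distant elements, so $W$ is transitive on $Z_j$.

(c) The last hub is the only one with exactly one glued port, and every hub has a leaf.

\emph{Primitivity.} Let $z_1\neq z_2$ be equivalent under an invariant equivalence relation. Suppose that for some $h$ exactly one of $hz_1,hz_2$ lies in $\supp L$. Then $L$ fixes the classes of all points in the ports of some hub. One of these ports is on a leaf, so some class is fixed by all lamps. By (b) there is only one class.

Otherwise $hz_1$ and $hz_2$ are moved by the same lamps for every $h$. Move $z_1$ into the glued port of the last hub. By (c), $z_2$ lies in that port too, say $z_2=qz_1$ with $q\in Q_x$. As we apply generators, the two points stay on a common sheet. The right translation of the sheet taking one to the other preserves the union of its ports and the port by which they entered, hence each port. So they are in the same port whenever they are in $\supp L$. It follows that $hz_2=\bar hq\bar h^{-1}hz_1$, where $\bar h$ is the image of $h$ in $Q$. By (b) the stabiliser of $z_1$ maps onto $Q$. Thus $q$ lies in all conjugates of $Q_x$, so $q=1$, a contradiction.

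The supports of $L$ and $q_*Lq_*^{-1}$ meet only on the attached path, so $g_*$ moves a bounded number of points. By Jordan's theorem on minimal degrees \cite[Section 3.3]{DM}, the image of $H$ contains $\Alt(Z_j)$ for large $j$. Equality holds because $H$ is perfect.
\end{proof}

\begin{prop}\label{small}
Let $H\in\cH$. There is a constant $\Delta$ such that, for every $\varepsilon>0$, the group $H$ maps onto a graph-wreath product $A=W_A\rtimes Y$ of growth rate less than $1+\varepsilon$ with the following properties.
\begin{enumerate}[(i)]
\item $Y=\Alt(Z)\times\Alt(Z')$, where $|Z|<|Z'|$ may be taken arbitrarily large. The vertex set is $Z\times Z'$, and any two vertices have a common distant vertex.
\item Finite subgroups of $H$ act freely on $Z$ and on $Z'$.
\item $Y$ is an admissible quotient of $H$, and the graph on $\cE_Y$ has degree at most $\Delta$.
\item $\langle N,F\rangle$ has finite image in $A$, and the quotient $A_*$ of $H$ satisfies \textup{(P2)}.
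\end{enumerate}
\end{prop}
\begin{proof}
Let $M=\langle N,F\rangle$, and let $\cE_0$ consist of the sides $qlC$ with $l\in L$ and $q\in\{1\}\cup\cA\cup Q_xq'$. The types in $M\cE_0$ lie in $\st(x)\cup Q_xq'x\neq X$. Apply Lemma \ref{thin} to $K_*$, and put $Y^\flat=H/K'[p]$, which is admissible by Lemma \ref{inherit}. Give $\cE_{Y^\flat}$ the least invariant graph in which the image of $M\cE_0$ is a clique. Lemma \ref{bend}, with $\Sigma=\{\bar C\}$ and $J=L\times L$, gives an epimorphism onto a graph-wreath product $H^\flat$ in which $M$ has finite image. Let $H_1^\flat$ be the quotient that keeps only the first factor of each lamp. A star or a stabiliser orbit of the new graph corresponds to a bounded number of sets $g_0Mg_1Mg_2Mg_3$. So $H_1^\flat\in\cH$ for large $p$.

Apply Lemma \ref{alt} to $H_1^\flat$, with $\Xi$ the image of $(F\cup N\cup Q)^6$. For large $\ell$ take $j=\log\ell+O(1)$, and put $Z=Z_j$, $Z'=Z_{j+1}$. Then $H_1^\flat$ maps onto $Y$. Join two points of $Z\times Z'$ if they differ in both coordinates. This gives (i), and (ii) holds because finite subgroups of $H$ embed in $Y^\flat$. A ball of radius $\ell+O(1)$ about $z$ embeds diagonally in $Z\times Z'$ as a clique.

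Let $\Sigma$ be the image of $\bar Cz$, where $\bar C\le Y^\flat$ is the stabiliser of the base vertex. Map $H^\flat_1$ to $Y$, and the second factor of the base lamp of $H^\flat$ to $L_\Sigma$. By Lemma \ref{alt}(iv) this defines a homomorphism $H^\flat\to A$. It sends the second factors at different vertices to diagonal subgroups on disjoint sets. Some translate of $\Sigma$ meets $\Sigma$ in one point and forms a clique with it. Taking commutators we obtain a single lamp, so the homomorphism is onto.

Cut a word of length $m\ell$ into $m$ blocks. By Lemma \ref{inverted},
\[
|\B_A(m\ell)|\le |Y|\,\bigl(61|Z||Z'|\bigr)^{mb\ell^{0.77}} .
\]
Since $|Z||Z'|=O(\ell^2)$, the growth rate tends to $1$ as $\ell\to\infty$.

Property (P1) for $Y$ follows from the choice of $\Xi$. The image of $N$ in $Y$ has bounded order, which gives $\Delta$ and, for large $\ell$, (P3). Let $f\in F$ and $c\in C\cup C'$ agree in $Y$. Then they agree in $H_1^\flat$, and so are trivial in $Y^\flat$. Their images in $H^\flat$ are therefore products of lamps at disjoint sets of vertices. Hence they are trivial in $H_1^\flat$, and their images in $A_*$ are configurations with disjoint supports. This proves (P2) for both $Y$ and $A_*$.
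\end{proof}

\section{Orders in finite quotients}\label{sec:orders}
In this section $H\in\cH$, and $Y=H/K$ is as in Proposition \ref{small}, with $|Z|$ large in terms of $\Delta$. We identify $K$ with $\rho(K)\le R$ and put $d=|Y|e(H)$.

For $\gamma\in R$, let $|\gamma|$ be the length of a cyclically reduced conjugate and $|\gamma|_v$ the number of letters $t_v^{\pm1}$ in it. This conjugate is a product of commuting \emph{factors}, one for each component of the non-commutation graph on its letters. Write $\gamma_v$ for the factor containing $t_v$.

\begin{lem}\label{lengths}
Let $g\in\B(n)$ have infinite order. Every factor of $g^d$ has length $dm/k$, with $k\mid e(H)$ and $1\le m\le\tau(H)n$.
\end{lem}
\begin{proof}
The group $R\rtimes Y$ acts on the CAT(0) cube complex of $R$. Consider the hyperplanes crossed by an axis of $g^d$. The group $\langle g\rangle$ permutes them freely, with $|g^d|/d\le\tau(H)n$ orbits. The factors correspond to the components of the non-crossing relation. If a component has $k$ images under $\langle g\rangle$ and meets $m$ orbits, then its factor has length $dm/k$.

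It remains to see that $w=g^{e(H)}$ preserves each component. After conjugation $w$ is cyclically reduced in $W$. As $w\in K_*$, no vertex in its support is adjacent to all the others, so its powers are reduced. By Lemma \ref{reduced} they spell an axis. Successive occurrences of a vertex in $w^\infty$ are joined by a chain of letters in which consecutive terms are at distant vertices and can be brought together by commutations. By (P1), the hyperplanes of consecutive terms have non-adjacent labels, as do the two hyperplanes of a single letter. So the shift by $w$ preserves components.
\end{proof}

Let $r$ be a prime, $D_j$ the mod $r$ dimension subgroups of $R$, and $K_j=K\cap D_j$. The $D_j$ are fully invariant and $\gamma^{r^i}\in D_{r^i}$ for all $\gamma$. By the Magnus expansion, a non-trivial element of word length less than $j$ is not in $D_j$. Let $\cT_v$ be the Bass--Serre tree of $R$ as an HNN extension with stable letter $t_v$, and let $\cG_{j,v}=D_j\backslash\cT_v$.

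The vertex and edge groups are retracts of $R$. So $\cT_v$ embeds in $\varprojlim\cG_{j,v}$, which is the standard pro-$r$ tree of the pro-$r$ completion $\widehat R$. We use two facts from \cite{RZ}: a connected closed subgraph of a pro-$r$ tree is a pro-$r$ tree, and an element fixing two vertices fixes the geodesic between them.

\begin{lem}\label{circles}
Let $\gamma,\gamma'\in R$ involve $t_v$, with $|\gamma|,|\gamma'|<r/4$. The following hold for every large power $j$ of $r$.
\begin{enumerate}[(i)]
\item The axis of $\gamma$ in $\cT_v$ covers an embedded circle in $\cG_{j,v}$.
\item If conjugates of $\gamma$ and $\gamma'$ give the same circle, then $|\gamma_v|/|\gamma|_v=|\gamma'_v|/|\gamma'|_v$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The closure $I$ of the axis is a pro-$r$ tree, on which $\overline{\langle\gamma\rangle}\cong\Z_r$ acts freely. The quotient is a finite graph with first Betti number one and no vertex of degree one, that is, a circle covered by the axis. For large $j$ it embeds in $\langle\gamma\rangle D_j\backslash\cT_v$. It now suffices to show that $\langle\gamma\rangle/\langle\gamma^j\rangle$ acts freely on the image of the axis in $\cG_{j,v}$. If not, take $\gamma$ cyclically reduced and let $\pi$ be the retraction killing $t_v$. After a cyclic permutation, $\gamma^{j/r}\pi(\gamma)^{-j/r}\in D_j$. But this element is non-trivial and has length less than $j$.

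(ii) Suppose that the circles agree for infinitely many $j$. By compactness, some conjugate $\delta$ of $\gamma'$ in $\widehat R$ has the same circles as $\gamma$ at all large levels. Put $a=|\gamma|_v$ and $a'=|\gamma'|_v$. The two elements rotate these circles by $a$ and $\pm a'$ edges. After inverting $\delta$ if necessary, $\delta^a=\eta\gamma^{a'}$, where $\eta$ fixes $I$ pointwise.

Let $t_u$ be a letter of $\gamma$ not commuting with $t_v$. The stabiliser of each edge of the axis in $\cT_v$ fixes a vertex of the axis in $\cT_u$, and these vertices are cofinal in both directions. So $\eta$ fixes that axis too. Repeating this, $\eta$ fixes the axis of $\gamma$ in $\cT_u$ for every letter $t_u$ of $\gamma_v$. Hence $\delta^{aj}$ and $\gamma^{a'j}$ have the same class in $H_1(\cG_{j,u};\Z_r)$. By (i), these classes are integral with $\ell^1$-norms $aj|\gamma'|_u$ and $a'j|\gamma|_u$. So $a|\gamma'|_u=a'|\gamma|_u$ for all such $u$. By symmetry $\gamma_v$ and $\gamma'_v$ have the same letters, and summing gives (ii).
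\end{proof}

The group $H$ acts on $\mathrm{Hom}(K_j,\mathbb Q)$. Let $U_{j,v}$ be the image of $H^1(\cG_{j,v};\mathbb Q)$ in this space.

\begin{lem}\label{scalar}
Let $r\nmid|Y|$ and $j\ge2$. No non-trivial element $u\in H$ of finite order acts as a scalar on a subspace of codimension at most one in $U_{j,v}$.
\end{lem}
\begin{proof}
Restriction from $K_2$ to $K_j$ is injective, so assume $j=2$. By (P2), a circuit in the coset graph of $\bar F$ yields an element of $K$ with non-zero crossing number at $v$. So $V=K/K_2$ is non-zero. Since $H$ is perfect and $r\nmid|Y|$, the group $Y$ fixes no non-trivial character of $V$. In particular $\dim V\ge|Z|-1$.

By \eqref{word}, $K$ has one orbit of edges on the subtree of $\cT_v$ spanned by the orbit of the base vertex, and the quotient graph is a loop. So $K=\langle K^0,k_0\rangle$, where $K^0$ is the stabiliser of the base vertex and $k_0$ moves it to a neighbour.

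Let $\psi$ be a character of $R/D_2$ that is trivial on the generators adjacent to $v$. The restrictions of such $\psi$ form a group $\Psi$ of index at most $r^\Delta$ in the dual of $V$. Let $t_v$ act on $\mathbb C$ by $z\mapsto\psi(t_v)z+1$, and every other generator by multiplication by its value under $\psi$. This is an action of $R$. If $\psi$ is non-trivial on $K^0$, then $K$ has no fixed point, so $K_2$ acts by translations, not all trivial. This gives a $\psi$-eigenvector of $V$ in $U_{2,v}\otimes\mathbb C$. Thus all but at most $r$ members of $\Psi$ occur there.

If $u$ acts as a scalar on a subspace of codimension at most one, then it moves at most two of the characters that occur. As $|\Psi|\ge r^2$, it must fix all of $\Psi$. Now $u$ is semiregular on $Z$ and $Z'$, so its class in each factor of $Y$ has size at least the fourth root of the order of that factor. By \cite[Theorem 1.1]{LS}, every element of $Y$ is a product of $b$ conjugates of $u$, for an absolute constant $b$. So $2b$ conjugates generate $Y$, and $Y$ fixes a subspace of codimension at most $2b\Delta$ in the dual of $V$. This is impossible for large $|Z|$.
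\end{proof}

Let $P$ be the product of the primes dividing $|Y|$; these include the primes dividing $d$. The \emph{$P$-part} of a rational number is its contribution from these primes.

\begin{prop}\label{orders}
There is a constant $b_0$ such that, for all integers $n_1\ge2$ and $s\ge b_0\log n_1$, there are a prime $r\nmid P$ and an admissible quotient $Y_1$ of $H$, mapping onto $Y$ with soluble kernel, with the following properties.
\begin{enumerate}[(i)]
\item Elements of $H$ of the same finite order are conjugate in $Y_1$.
\item The exponent of $Y_1$ divides $P^{2s}$ times a power of $r$.
\item For $n\geq2$ and $g\in\B(n)$ of infinite order, the $r$-part of the order of $\bar g$ takes at most $2+\log n$ values.
\item If moreover $n\le n_1$, then the $P$-part of the order of $\bar g$ is that of $P^sk/m$, for some $k\mid e(H)$ and $1\le m\le\tau(H)n$.
\end{enumerate}
\end{prop}
\begin{proof}
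Consider all $H$-conjugates $\gamma$ of the elements $g^d$, for $g\in\B(n_1)$ of infinite order. They lie in finitely many conjugacy classes of $R$, and $|\gamma|\le d\tau(H)n_1$. Choose $r>4d\tau(H)n_1$, and a power $j>1$ of $r$ for which Lemma \ref{circles} applies to all of them. They determine finitely many circles $c\subset\cG_{j,v}$. By Lemma \ref{circles}(ii), the weight $\omega_c=|c|\,|\gamma_v|/|\gamma|_v$ depends only on $c$. Its valuation at a prime dividing $P$ is $O(\log n_1)$ in absolute value. So for large $b_0$, the $P$-part $M_c$ of $P^s/\omega_c$ is an integer.

Distinct circles are not parallel in homology. By Lemma \ref{scalar} we may choose an integral class $\lambda_c$ on $\cG_{j,v}$ such that:
\begin{itemize}
\item $\lambda_c$ vanishes on $c$ but on none of our other circles in this graph;
\item $\lambda_c$ and $u\lambda_c$ are linearly independent on $K_j$, for every non-trivial $u\in H$ of finite order.
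\end{itemize}
Put $\chi_c=\zeta^{\lambda_c}$, where $\zeta$ is a root of unity whose order is a large power of $r$. Then $\chi_c(\gamma^j)\ne1$ whenever $\gamma$ has a circle other than $c$ in $\cG_{j,v}$, and no such $u$ normalises $K_j\cap\ker\chi_c$.

The circle $c$ is part of a free basis of $\pi_1\cG_{j,v}$. So there is a homomorphism $\varphi_c$ from $D_j$, through $\pi_1\cG_{j,v}$, to the affine group of $\Z[\zeta]/M_c$, which has linear part $\chi_c$ and sends $c$ to translation by $1$. Choose a power $j'\ge j$ of $r$ with $D_{j'}\le\ker\chi_c$ for all $c$. Let $Y_1$ be the quotient of $H$ by the normal core of $K_{j'}\cap\bigcap_c\ker\varphi_c$. The kernel $E$ of $Y_1\to H/K_{j'}$ is abelian, and (ii) is clear. The order of $g^d$ modulo $D_{j'}$ lies between $j'/(d\tau(H)n)$ and $j'$, which gives (iii).

For (iv), note that $\varphi_c(\gamma^j)$ has $r$-power order unless $c$ is a circle of $\gamma$. If it is, then $\gamma^j$ winds $\mu=j|\gamma|_v/|c|$ times round $c$, and $\varphi_c(\gamma^j)$ is translation by $\mu$ times a unit. Now $\mu\omega_c=j|\gamma_v|=jdm/k$ by Lemma \ref{lengths}. So the order of this translation is the $P$-part of $P^sk/(dm)$, which is divisible by $P$ if $b_0$ is large. The $P$-part of the order of $\bar g$ is therefore the least common multiple of the $P$-parts of $P^sk/m$ over the factors of $g^d$. Write the fractions $k/m$ in lowest terms, and take the least common multiple of the numerators and the greatest common divisor of the denominators. This gives (iv).

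For (i), let $u,u'$ have the same finite order. They are semiregular on $Z$ and $Z'$, hence conjugate in $Y$, and then conjugate in $H/K_{j'}$ by the Schur--Zassenhaus theorem. The group $K_j$ acts on $E$ through an $r$-group, and $r\nmid|E|$. So $E$ is a direct sum of components indexed by the distinct conjugates of the groups $K_j\cap\ker\chi_c$. The group $\langle u\rangle$ permutes these freely. Hence $H^1(\langle u\rangle,E)=0$, and $u,u'$ are conjugate in $Y_1$.

It remains to check admissibility, and (P1) is inherited from $Y$. If $f\in F$ and $f'\in C\cup C'$ agree in $Y_1$, then they lie in $K$ and are words in disjoint sets of generators of $R$. Applying a retraction shows that both lie in $D_{j'}$. Each conjugate of each $\varphi_c$ kills one of them, and hence both. This is (P2).

Finally, let $h$ fix all sides of $Y_1$, so that $h\in K$. For every $v$, it agrees in $Y_1$ with an element of $K$ that is conjugate in $R$ to a word without $t_v$. If $h\in D_i$ with $i<j'$, then its class in $D_i/D_{i+1}$ is fixed by every retraction that kills one generator, and so is trivial. Hence $h\in D_{j'}$. It is then killed by all conjugates of the $\varphi_c$, which is (P3).
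\end{proof}

\section{The limit group}\label{sec:main}
We now combine the previous two sections into a step that can be iterated.

\begin{prop}\label{step}
Let $H\in\cH$, let $\varepsilon>0$, and let $m$ satisfy $\kappa(H)\le\log m$. There are an epimorphism $H\to H'\in\cH$ and an integer $m'>m$, with $\kappa(H')\le\log m'$, such that:
\begin{enumerate}[(i)]
\item finite subgroups of $H$ embed in $H'$, and elements of $H$ of the same finite order are conjugate in $H'$;
\item $H'$ has growth rate less than $1+\varepsilon$ and has a finite subgroup of order greater than $m$;
\item for $m\le n\le m'$, the elements of $\B(n)$ have finite order in $H'$, and at most $200\,n\log^3n$ orders occur;
\item if $1\neq g\in\B(m)$ has finite order in $H$, then its normal closure in $H'$ contains an involution.
\end{enumerate}
\end{prop}
\begin{proof}
We make the choices in the order in which they appear.

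\emph{The group $\Gamma$.} Take $A=W_A\rtimes Y$ from Proposition \ref{small}, with growth rate less than $1+\varepsilon$, and let $K_A$ be the kernel of $A\to A_*$. By Lemma \ref{indep}, four sides of $A_*$ of one type give an epimorphism $K_A\to\Gr$. Fix it. For $g\in\B(n)$ we have $g^{30|Y|}\in K_A$. By (G3), the images in $\Gr$ of all its conjugates have order dividing a power of two, $\theta(n)=O(n^{3/2})$.

Choose $b\ge b_0$, then a large $n_1\ge m$, and put $s=\lceil b\log n_1\rceil$, so that:
\begin{enumerate}[(a)]
\item the $P$-part of $P^s/i$ is divisible by $30|Y|\theta(n_1)$ for all $i\le\tau(H)n_1$;
\item for $n\ge n_1$, the number $30|Y|\theta(n)P^{2s}$ has at most $n$ divisors.
\end{enumerate}
This is possible because the number of divisors in (b) is bounded by a fixed power of $\log n$. Take $Y_1$ and $r$ from Proposition \ref{orders}.

Since $W_A$ is perfect and $Y_1\to Y$ has soluble kernel, the image of $H$ in $A\times Y_1$ is $\Gamma=W_A\rtimes Y_1$. It has the same growth rate as $A$. A finite cyclic subgroup of $H$ acts freely on the vertices of $A$, so its image is conjugate into $Y_1$. Hence elements of $H$ of the same finite order are conjugate in $\Gamma$. The finite quotient $\Gamma/K_A$ of $H$ is a subdirect product of $A_*$ and $Y_1$, so it satisfies (P1) and (P2). The image of $\langle N,F\rangle$ in $\Gamma$ is finite, so it embeds in $\Gamma/K_A$.

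\emph{The finite group $Y'$.} Let $Z_\infty=\Gamma\times_{K_A}\Omega$, with base point $\xi$. The set $C\xi$ is finite. Let $\Sigma_0$ be the finite union of its translates corresponding to the paths of the generators and to the two sets $\Sigma,l_0\Sigma$ in Lemma \ref{bend}. With the constant $b$ of Lemma \ref{inverted}, choose $\ell$ such that
\begin{equation}\label{ell}
|\B_\Gamma(\ell)|\,(61b\ell)^{b\ell^{0.77}}<(1+\varepsilon)^\ell .
\end{equation}
Let $\Theta$ be a ball about $\xi$ containing $\Theta_\ell$ and $(N\cup N\cA N\cup F\cup Fq')C\xi$. Let $M\le K_A$ be generated by the loops of $\Theta$ at $\xi$. Then $\Theta$ maps to $\Gamma/M$ compatibly with the generators.

For the moment, sides are those of $A$; choose a finite set $\cE_0$ for $M$. Let $K'$ be the normal core in $A$ of the preimage of the $j$th level stabiliser of $\Gr$, where $2^j>|\cE_0|$. Both $K'$ and $M$ lie in the preimage of the stabiliser of $1^j$. This preimage has at least $2^j$ orbits on sides, because the stabiliser of any of the four chosen sides dies in $\Gr$. So Lemma \ref{thin} applies to $K'$ and gives $K''=K'[p_1][p_2]$. By Lemma \ref{inherit}, $A/K''$ is faithful on its sides.

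Choose $m'>n_1$ large in terms of all the data so far. Then choose a very large prime $p$ and put $Y'=\Gamma/K''[p]$. We take $p_1,p_2,p$ distinct and coprime to $rP$.

\emph{The group $H'$.} In $Y'/\bar M$, with base point $\xi$, put $\Sigma=\bar C\xi$. The intersection of all translates of $\Sigma$ containing $\xi$ is a block. Let $X'$ be the set of its translates, and keep the names $\xi$, $\Sigma$, $\Theta$ for the images in $X'$. The stabiliser of $\xi\in X'$ lies in $\bar C\bar M$, so $X'$ maps to the set of sides of the quotient $\Gamma/K_A$ of $H$. Give $X'$ the least invariant graph in which
\[
\Theta,\qquad \bar M\bar C\xi,\qquad \langle g\rangle\B(m')\Theta\quad(g\in\B(m'))
\]
are cliques, and let $H'=W'\rtimes Y'$ be the graph-wreath product. Lemma \ref{bend} gives $\beta:H\to H'$. The translates of $\Sigma$ containing $\xi$ lie in the clique $\bar M\bar C\xi$ and have intersection $\{\xi\}$. Taking commutators of the corresponding diagonal subgroups gives $L_\xi$, so $\beta$ is onto.

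We check that $H'\in\cH$. Every element of $Y'$ has order $O(p)$. So the preimage in $Y'$ of a star, or of an orbit of the stabiliser of $\xi$, lies in $O(p)$ sets $g_0\bar Mg_1\bar Mg_2\bar Mg_3$. By Lemma \ref{thin} it has density $O(1/p)$.

Let $E$ be the kernel of the action on $X'$. Its image in $Y_1$ lies in $\bar C$, so is trivial by (P3). Put $V=K''/K''[p]$. Since $E\subset\bar C\bar M$ and $p>|\bar C|$, we have $E\cap V\le\bar M$. Thus some crossing number vanishes on $E\cap V$; by invariance all of them do, and $E\cap V=1$. So $E$ centralises $V$. It preserves the types of the sides of $A/K''$, so by Lemma \ref{indep} it fixes each of these sides. Hence $E\le V$, and $E=1$. Thus $H'\in\cH$.

We have $\tau(H')\le4|\Sigma|\tau(H)$, and $e(H')$ divides $30p|\Gamma/K''|$. So $\kappa(H')$ is bounded independently of $m'$ and $p$, and we may assume $\kappa(H')\le\log m'$.

\emph{The four properties.} Finite subgroups of $H$ embed in $Y$. By Lemma \ref{bend}, an element of finite order is conjugate in $H'$ to its image in $Y'$, which is a quotient of $\Gamma$. This proves (i). Lemma \ref{inverted} and \eqref{ell} give $|\B_{H'}(\ell)|<(1+\varepsilon)^\ell$, and $|Y'|\geq p$. This proves (ii).

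For $g\in\B(m')$ we have $\beta(g)\in L^\sigma\rtimes Y'_\sigma$, where $\sigma=\langle g\rangle\B(m')\Theta$. So the order of $\beta(g)$ is its order in $Y'$ times a divisor of $30$. The order in $Y'$ is the least common multiple of the orders in $Y_1$ and in $A/K''[p]$, and for $g\in\B(n)$ the latter divides $30|Y|\theta(n)p_1p_2p$.

Let $m\le n\le m'$. Elements of finite order in $H$ contribute at most $\kappa(H)$ orders. For the other elements of $\B(n)$, consider the order in $Y'$. Its $P$-part takes at most $\kappa(H)^2n$ values: this follows from (a) and Proposition \ref{orders}(iv) if $n\le n_1$, and from (b) and Proposition \ref{orders}(ii) otherwise. Its $r$-part takes at most $2+\log n$ values, and its remaining part at most $8$. The total number of orders in $H'$ is at most
\[
\kappa(H)+64(2+\log n)\kappa(H)^2n\le200\,n\log^3n ,
\]
which proves (iii).

In (iv), $g$ moves a side of $Y_1$ by (P3). We may assume that $\B(m')$ maps onto $Y_1$, so $g$ moves a vertex $y\in\sigma$. The commutators $[[\beta(g),l],l']$ with $l,l'\in L_y$ then generate $L_y$.
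\end{proof}

\begin{thm}\label{main}
There is an infinite simple torsion group $G=\langle S\rangle$ of intermediate growth in which elements of the same order are conjugate, and $c_{G,S}(n)\le 200\,n\log^3 n$ for all large $n$. In particular, Conjecture \ref{conj} is false for groups of subexponential growth.
\end{thm}
\begin{proof}
The group $H_0=L*L$ lies in $\cH$: let $Q=L$ act regularly on a graph with $60$ vertices and no edges. Fix a generating set $S$ and an $m_0$ with $\kappa(H_0)\le\log m_0$. Apply Proposition \ref{step} repeatedly, with $\varepsilon\to0$, to obtain epimorphisms $H_0\to H_1\to\cdots$ and integers $m_0<m_1<\cdots$. Let $G$ be the direct limit.

Every element acquires finite order at some stage, by (iii), and keeps that order afterwards, by (i). So $G$ is a torsion group, and by (i) elements of the same order are conjugate. For $m_k\le n\le m_{k+1}$, property (iii) then bounds $c_{G,S}(n)$ as claimed.

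By (i) and (ii), $G$ contains arbitrarily large finite subgroups and has growth rate $1$. A finitely generated infinite torsion group is not virtually nilpotent, so by \cite{Gro} the growth of $G$ is intermediate. In particular $G$ is amenable.

By (iv), a non-trivial normal subgroup of $G$ contains an involution, and hence all involutions. These generate $G$, as they generate $H_0$. So $G$ is simple.
\end{proof}

\section{Remarks and open questions}
The construction gives no explicit subexponential bound on the growth of $G$, because the scales $m_k$ increase very quickly.

\begin{quR}
Is there a group of polynomial conjugacy growth that is not virtually nilpotent and has growth at most $\exp(n^\alpha)$ for some $\alpha<1$?
\end{quR}

Each step destroys the finite quotients used in the previous one, and this seems essential to the method.

\begin{quR}
Is every finitely generated residually finite group of polynomial conjugacy growth virtually nilpotent?
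\end{quR}

An element of infinite order that is conjugate to one of its proper powers forces exponential growth. A group of subexponential growth with finitely many conjugacy classes must therefore have finite exponent, which leaves the following case.

\begin{quR}
Can a group of intermediate growth have unbounded but arbitrarily slow conjugacy growth?
\end{quR}

\end{document}
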